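\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Problem}{Problem}

\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\hS}{\hat S}
\newcommand{\lr}{\leftrightarrow}

\begin{document}
\title{Glauber Dynamics and Reconstruction\\ on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Glauber dynamics for the ferromagnetic Ising model on arbitrary
graphs of bounded degree. Berger, Kenyon, Mossel and Peres proved that a bounded
relaxation time forces point-to-set correlations to decay exponentially, and
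asked for a converse. We show that on every family of such graphs the two
properties have the same threshold $\beta_*$, the point at which the matrix of
pair correlations becomes unbounded on $\ell^2$. For $\beta>\beta_*$ the
point-to-set correlation at distance $r$ is at least of order $r^{-1/2}$.
The converse therefore holds at every temperature but one, and we show that it
can fail at that one. We then prove that on a transitive graph $\beta_*$
exceeds the uniqueness threshold if and only if the graph is nonamenable.
Thus the regime found on trees, in which a uniform spectral gap coexists with
several Gibbs measures, occurs on every nonamenable Cayley graph and in every
regular hyperbolic tiling.
\end{abstract}

\section{Introduction}

\subsubsection*{Context}
For the Ising model on a regular tree, Berger, Kenyon, Mossel and Peres
\cite{BKMP} found that Glauber dynamics does not slow down when the Gibbs
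measure ceases to be unique. It slows down at a lower temperature, where the
spin at the root can first be reconstructed from distant spins in a typical
configuration \cite{BRZ,Io,EKPS}. They also proved one half of this picture for
all graphs of bounded degree: a uniform spectral gap implies exponential decay
of point-to-set correlations. Their Problem~3 asks whether the other half holds
for the Ising model with free boundary conditions.

The difficulty is that spheres may grow much faster than correlations decay.
A union bound over a sphere is then useless, and on a general graph there is no
recursion or symmetry to take its place.

We answer this question. We then determine which transitive graphs share with
trees a range of temperatures where the dynamics is fast although the Gibbs
measure is not unique.

\subsubsection*{Setup}
\noindent{\bf The graphs.}
Let $\G$ be a family of finite connected graphs $H=(V,E)$ with degrees at most
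$\Delta$, where $\Delta\ge2$. We write $n=|V|$. The main example is the family
of balls $G_r$ around a vertex $o$ of an infinite connected graph $G$.

\smallskip\noindent{\bf The Ising model.}
At inverse temperature $\beta\ge0$, the measure $\mu$ on $\{-1,1\}^V$ is given by
\[
\mu[\sigma]\propto\exp\Big(\beta\sum_{\{u,v\}\in E}\sigma_u\sigma_v
+\sum_v g_v\sigma_v\Big).
\]
The external field $g$ is zero unless we say otherwise. Boundary conditions are
a special case of external fields. In zero field let
$S(x,y)=\mu[\sigma_x\sigma_y]$, and let $\Lambda_H(\beta)$ be the norm of the
matrix $S$ on $\ell^2(V)$. Put
\[
\Lambda(\beta)=\sup_{H\in\G}\Lambda_H(\beta),\qquad
\beta_*=\sup\{\beta:\Lambda(\beta)<\infty\}.
\]

\noindent{\bf Mixing times.}
In the heat-bath Glauber dynamics each spin is resampled at rate $1$ from its
conditional law given the others. The relaxation time $\tau_2$ is the inverse
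of the spectral gap, and $\tau_1$ is the total variation mixing time.

\begin{Definition}
For $x\in V$ and $A\subset V$, the {\bf point-to-set correlation} is
\[
\eps_H(x,A)=\big\|\,\mu[\sigma_x\mid\sigma_{V\setminus A}]\,\big\|_{L^2(\mu)} .
\]
We let $\eps_\beta(r)$ be the supremum of $\eps_H(x,\{y:d(x,y)<r\})$ over all
$H\in\G$ and all vertices $x$ of $H$.
\end{Definition}
\noindent
Thus $\eps_H(x,A)$ is the largest correlation coefficient between $\sigma_x$
and a function of the spins outside $A$.

\medskip\noindent{\bf Spectral gap and correlations.}
\begin{Theorem}\label{thm:main}
For every family $\G$ of bounded degree the following hold, with positive
constants $c,C$ that depend on $\G$ and $\beta$.
\begin{enumerate}
\item If $\beta<\beta_*$, then $\tau_2\le C$ for every $H\in\G$ and every
external field. In zero field, $\tau_1\le C\log(2n)$ and
$\eps_\beta(r)\le Ce^{-cr}$.
\item If $\beta\ge\beta_*$, then $\sup_{H\in\G}\tau_2=\infty$.
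\item If $\beta>\beta_*$, then $\eps_\beta(r)\ge c/\sqrt r$ for all $r\ge1$.
\end{enumerate}
In particular, for $\beta\ne\beta_*$ a uniform spectral gap is equivalent to
uniform exponential decay of point-to-set correlations.
\end{Theorem}

Parts 1 and 2 follow from \cite{BKMP} and the method of Bauerschmidt and
Dagallier \cite{BD}. The new statement is part 3. On the $b$-ary tree
$\tanh\beta_*=1/\sqrt b$, so $\beta_*$ extends the Kesten--Stigum threshold to
general graphs. Part 3 comes from a criterion that can be checked at a single
scale.

\begin{Theorem}\label{thm:criterion}
For every $\Delta$ and $\delta>0$ there are $c,C>0$ with the following property.
Let $H$ be a finite connected graph with degrees at most $\Delta$, let
$\beta\ge\delta$, and let $N\ge1$. Suppose that for each vertex $x$ there is a
set $A_x$ of at most $N$ vertices such that, at inverse temperature $\beta$,
\[
\eps_H(x,A_x)^2\le \frac{c}{\log (2N)} .
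\]
Then $\Lambda_H(\beta-\delta)\le CN\log(2N)$. Consequently, at inverse
temperature $\beta-\delta$ and in every external field,
$\tau_2\le\exp\big(2\Delta\beta CN\log(2N)\big)$.
\end{Theorem}

The loss in temperature cannot be removed.

\begin{Proposition}\label{prop:example}
There is a family of bounded degree for which $\eps_{\beta_*}(r)$ decays
exponentially in $r$, although the relaxation time at $\beta_*$ is unbounded.
\end{Proposition}

\noindent{\bf The intermediate regime.}
Let $G$ be an infinite, connected, transitive graph of degree $\Delta$, and let
$\G=\{G_r\}$. The graph is {\bf nonamenable} if its Cheeger constant
$\iota=\inf|\partial_EA|/|A|$ is positive. Here $A$ ranges over finite nonempty
vertex sets and $\partial_EA$ is the set of edges leaving $A$. Let $\beta_c$ be
the threshold for uniqueness of the Gibbs measure. The free Gibbs measure is
the limit of the Ising measures on $G_r$, and
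$\chi(\beta)=\sum_yS(o,y)$ denotes its susceptibility.

\begin{Theorem}\label{thm:transitive}
If $G$ is amenable, then $\beta_*=\beta_c$. If $G$ is nonamenable, then
\[
\beta_c<\beta_*<\infty ,
\]
and $\chi(\beta)\le 1/(\iota(\beta_c-\beta))$ for $\beta<\beta_c$.
For $\beta_c<\beta<\beta_*$ there are several Gibbs measures, but
$\tau_2(G_r)=O(1)$. In this range the free Gibbs measure is extremal, so it is
not a mixture of the plus and minus measures.
\end{Theorem}

Table~\ref{table} collects the conclusions. The theorem also gives the bubble
condition at $\beta_c$, since $\sum_yS(o,y)^2\le\Lambda$.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}\hline
Inverse temp. & Gibbs measures & $\eps_\beta(r)$ & $\tau_2(G_r)$\\ \hline\hline
$\beta<\beta_c$ & one & $\le Ce^{-cr}$ & $O(1)$\\ \hline
$\beta_c<\beta<\beta_*$ & several & $\le Ce^{-cr}$ & $O(1)$\\ \hline
$\beta>\beta_*$ & several & $\ge c/\sqrt r$ & unbounded\\ \hline
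\end{tabular}
\caption{The Ising model on a nonamenable transitive graph. All three regimes
are nonempty.}\label{table}
\end{table}

\noindent{\bf Earlier work.}
On trees, boundary conditions were studied in \cite{MSW} and the critical
temperature in \cite{DLP}. Bianchi \cite{Bi} treated plus boundary conditions on
a class of hyperbolic graphs at low temperature. On general graphs a uniform gap
was known in the uniqueness regime of the tree with the same degree \cite{MS},
and when the susceptibility, or just $\Lambda$, is bounded \cite{BD}.
Montanari and Semerjian \cite{MoSe} bounded the time needed for the
autocorrelation of one spin to reach a fixed level in terms of point-to-set
correlations; this does not bound the spectral gap. Yin and Khemani \cite{YK}
obtain a gap from a different decay hypothesis, imposed along a whole path of
Gibbs states.

Nonamenability is characterized by a phase transition in nonzero field
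\cite{JS}. In zero field, all invariant Gibbs measures on an amenable transitive
graph are mixtures of the plus and minus measures \cite{Ra}. Wu \cite{Wu} and
Schonmann \cite{Sc} showed that this fails on some strongly nonamenable graphs;
see \cite{Ly} for a survey and \cite{H3} for the planar case. Hutchcroft
\cite{H3} proved continuity of the transition on nonamenable unimodular
transitive graphs. The use of the $\ell^2$ norm as a threshold comes from his
work on percolation \cite{H1,H2}, where he conjectured the analogue of
$\beta_c<\beta_*$. That conjecture was recently proved in \cite{OA}; we do not
use this result.

\subsubsection*{Plan of the paper}
Section~\ref{sec:tools} recalls the correlation inequalities we need, and
Section~\ref{sec:gap} compares $\tau_2$ with $\Lambda_H$.
In Section~\ref{sec:criterion} we prove Theorems~\ref{thm:criterion}
and~\ref{thm:main}. The idea is to estimate a spin at $\beta$ by a linear
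combination of the other spins, with weights given by the correlations at
$\beta-\delta$. Section~\ref{sec:example} constructs the example of
Proposition~\ref{prop:example}. In Section~\ref{sec:nonamenable} we prove
Theorem~\ref{thm:transitive} by a second moment argument, which counts the
places where a path in the high temperature expansion follows a random walk.

\section{Correlation Inequalities}\label{sec:tools}

Here $H$ is finite and $\theta=\tanh\beta$. For $F\subset E$, let $S_F$ be the
correlation matrix of the model that keeps only the edges in $F$. For
$U\subset V$, let $S^U$ be that of the subgraph induced on $U$, extended by
zero outside $U\times U$. We use three known facts.
\begin{itemize}
\item {\em Griffiths' inequalities.} The entries of $S_F$ increase with $F$ and
$\beta$, and $S(x,y)\ge S(x,z)S(z,y)$. In particular $S(x,y)\ge\theta^{d(x,y)}$.
\item {\em The Gaussian inequality} \cite{Ne}. For vertices
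$x_1,\dots,x_{2k}$, not necessarily distinct,
$\mu[\sigma_{x_1}\cdots\sigma_{x_{2k}}]$ is at most the sum, over all pairings
of $\{1,\dots,2k\}$, of $\prod_{\{i,j\}}S(x_i,x_j)$.
\item {\em The Ding--Song--Sun inequality} \cite[Corollary 1.3]{DSS}, together
with FKG. In every external field, $0\le\Cov(\sigma_x,\sigma_y)\le S(x,y)$.
\end{itemize}

\noindent{\bf Backbones.}
We recall the path expansion of \cite{Ai,AF}. Fix an order on the edges. A step
from $w$ to $w'$ {\em cancels} the edge $\{w,w'\}$ and all earlier edges at $w$.
Let $\bar\gamma$ be the set of edges cancelled by the steps of a path $\gamma$.
The path is {\em admissible} in $F$ if each step uses an edge of $F$ that no
previous step has cancelled. Let $Z_F=\sum_\omega\theta^{|\omega|}$, summed over
the sets $\omega\subset F$ with all degrees even. Define
\[
\rho_F(\gamma)=\theta^{|\gamma|}Z_{F\setminus\bar\gamma}/Z_F
\]
for admissible paths, and $\rho_F(\gamma)=0$ for the others. We write
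$\rho=\rho_E$. Let $\Gamma(x,y)$ be the set of paths from $x$ to $y$ that visit
$y$ only at their end.

The numerator of the high temperature expansion of $S_F(x,y)$ is a sum over sets
$\omega\subset F$ with odd degree exactly at $x$ and $y$. The {\em backbone} of
$\omega$ starts at $x$, always takes the first unused edge of $\omega$, and
stops on reaching $y$. Given that the backbone is $\gamma$, the rest of $\omega$
is an arbitrary even subgraph of $F\setminus\bar\gamma$. This gives the first
identity below, and the second is immediate from the definition:
\begin{equation}\label{eq:backbone}
S_F(x,y)=\sum_{\gamma\in\Gamma(x,y)}\rho_F(\gamma),\qquad
\rho_F(\gamma\gamma')=\rho_F(\gamma)\rho_{F\setminus\bar\gamma}(\gamma').
\end{equation}
For $e=\{u,v\}\in F$, the ratio $Z_F/Z_{F\setminus e}=1+\theta S_{F\setminus e}(u,v)$
lies in $[1,2]$ and increases with $F$. Hence, if $\gamma$ is admissible in
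$F'\subset F$,
\begin{equation}\label{eq:weights}
(\theta2^{-\Delta})^{|\gamma|}\le\rho_F(\gamma)\le\rho_{F'}(\gamma).
\end{equation}

The next lemma is a form of the Simon--Lieb inequality \cite{Si,Lieb,DT}.

\begin{Lemma}\label{lem:SL}
If $u\in D\subset U$, then for every $x$,
\begin{equation}\label{eq:SL}
S^U(x,u)\le\sum_{z\in D}S^{(U\setminus D)\cup\{z\}}(x,z)\,S^U(z,u).
\end{equation}
If $x\in U$ and $z\notin U$, then
$S^{U\cup\{z\}}(x,z)\le\theta\sum_{z'\sim z}S^U(x,z')$.
\end{Lemma}
\begin{proof}
Cut each path in $\Gamma(x,u)$ at its first visit $z$ to $D$. By
(\ref{eq:backbone}) and Griffiths' inequalities, the second pieces contribute at
most $S^U(z,u)$. By (\ref{eq:weights}), the first pieces contribute at most
$S^{(U\setminus D)\cup\{z\}}(x,z)$.

For the second claim, group the paths by their last edge $\{z',z\}$. By
(\ref{eq:weights}), a group weighs at most the correlation of $x$ and $z$ in the
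graph made of $U$ and this one edge. That correlation is $\theta S^U(x,z')$.
\end{proof}

\section{Relaxation Time and the Correlation Matrix}\label{sec:gap}

The upper bound below is essentially that of \cite{BD}. We include a proof, by
stochastic localization as in \cite{CE}, to cover heat-bath rates in arbitrary
fields.

\begin{Proposition}\label{prop:gap}
Let $K=\exp(2\Delta\beta\Lambda_H(\beta))$. In every external field
$\tau_2\le K$. In zero field $\tau_2\ge\Lambda_H(\beta)$ and
$\tau_1\le C(\Delta,\beta)K\log(2n)$.
\end{Proposition}
\begin{proof}
The function $\sum_va_v\sigma_v$ has variance $\langle a,Sa\rangle$ and Dirichlet
form at most $\|a\|_2^2$. This proves the lower bound.

Let $M$ be the adjacency matrix plus $\Delta I$, so that its spectrum lies in
$[0,2\Delta]$. Draw $\sigma$ from $\mu$, and let $Y_t$ be $tM^{1/2}\sigma$ plus an
independent Brownian motion. For $t\le\beta$, the law $\nu_t$ of $\sigma$ given
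$(Y_s)_{s\le t}$ is an Ising measure at inverse temperature $\beta-t$ in a random
field. For $f>0$ write $\Ent_\nu f=\nu[f\log f]-\nu[f]\log\nu[f]$. It\^o's
formula gives
\[
\frac{d}{dt}\E\,\Ent_{\nu_t}f
=-\frac12\,\E\,\frac{\|M^{1/2}\Cov_{\nu_t}(f,\sigma)\|_2^2}{\nu_t[f]} .
\]
By the Ding--Song--Sun inequality, every exponential tilt of $\nu_t$ has a
covariance matrix of norm at most $\Lambda_H=\Lambda_H(\beta)$. So
$\log\nu_t[e^{\langle a,\sigma-\nu_t[\sigma]\rangle}]\le\Lambda_H\|a\|_2^2/2$ for
all $a$. The variational formula for entropy then yields
\[
\|\Cov_{\nu_t}(f,\sigma)\|_2^2\le2\Lambda_H\,\nu_t[f]\,\Ent_{\nu_t}f .
\]
It follows that $\Ent_\mu f\le K\,\E\,\Ent_{\nu_\beta}f$. Since $\nu_\beta$ is a
product measure, its entropy tensorizes. Removing the conditioning on $Y$ by
Jensen's inequality, we get
\[
\Ent_\mu f\le K\sum_v\mu[\Ent_vf],
\]
where $\Ent_v$ refers to the conditional law of $\sigma_v$ given the other spins.
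Linearizing around $f=1$ gives $\tau_2\le K$. Also
$\Ent_vf\le\Cov_v(f,\log f)$, so relative entropy decays at rate at least $1/K$.
In zero field it starts below $n(\log2+\Delta\beta)$, and Pinsker's inequality
bounds $\tau_1$.
\end{proof}

\begin{Lemma}\label{lem:open}
If $\Lambda(\beta)<\infty$, then $\beta_*\ge\beta+1/(\Delta\Lambda(\beta))$.
\end{Lemma}
\begin{proof}
By the Gaussian inequality for four points,
\[
\frac{d}{d\beta}S(x,y)=\sum_{\{u,v\}\in E}\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)
\le\sum_u\sum_{v\sim u}S(x,u)S(v,y).
\]
Testing against the Perron vector of $S$ gives
$\Lambda_H'\le\Delta\Lambda_H^2$. So $1/\Lambda_H$ is $\Delta$-Lipschitz for each
$H$.
\end{proof}

Finally, \cite[Proposition 5.1]{BKMP} states that if $f$ and $f'$ have mean zero
and depend on the spins in sets $A$ and $A'$ at distance $r$, then
\begin{equation}\label{eq:BKMP}
\mu[ff']\le\Big(e^{-r/(e^2\Delta\tau_2)}+4\sqrt{|A|}\,e^{-r/2}\Big)
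\|f\|_2\|f'\|_2 .
\end{equation}

\section{Proof of Theorems \ref{thm:criterion} and \ref{thm:main}}
\label{sec:criterion}

Fix $H$ and $0\le s\le\beta-\delta$. The measure $\mu$ and the matrix $S$ refer to
$\beta$, and $\hS$ is the correlation matrix at $s$. Our estimator for $\sigma_x$
is
\[
X_x=\sum_u\hS(x,u)\sigma_u .
\]
Observe that $\mu[X_x\sigma_y]=(\hS S)(x,y)$. Define
\[
B=\max_x\mu[X_x\sigma_x],\qquad W=\max_x\mu[X_x^2],\qquad
\Psi=\max_{x,y}\frac{(\hS S)(x,y)}{S(x,y)} .
\]
Think of $B$ as the signal and of $W$ as the noise. These quantities satisfy
\begin{equation}\label{eq:easy}
B^2\le W\le\Psi B\le\Psi^2,\qquad\Lambda_H(s)\le\Psi .
\end{equation}
The first inequality is Cauchy--Schwarz. The second holds because
$\mu[X_x^2]=\sum_y(\hS S)(x,y)\hS(x,y)$, and the third by taking $y=x$ in the
definition of $\Psi$. The last holds because the positive vector $S(\cdot,y)$
satisfies $\hS S(\cdot,y)\le\Psi S(\cdot,y)$.

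The main point is that $W\le\Psi^2$ can almost be reversed.

\begin{Proposition}\label{prop:key}
Let $k=\lceil\log(10(\Delta+1)\Psi)\rceil$ and $K=60(1+1/\delta)^2k$. Then
$\Psi^2\le KW$. Consequently $\Psi\le KB$ and $W\le KB^2$.
\end{Proposition}

This plays the role of the Aizenman--Graham inequality \cite{AG}, which compares
a derivative in $\beta$ with the bubble diagram at one temperature. A
differential inequality would not suffice here, because our hypothesis concerns
only the temperature $\beta$, where the derivative may be huge. We first deduce
the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $M=CN\log(2N)$, and let $K$ be the constant of Proposition~\ref{prop:key}
when $\Psi=M$. Choose $C=C(\Delta,\delta)$ so large that $M>4KN$ for all $N$.
Then choose $c$ so small that $\eps=(c/\log(2N))^{1/2}$ satisfies
$\eps\sqrt K\le1/2$ for all $N$.

The quantity $\Psi$ is continuous in $s$ and equals $1$ at $s=0$. Suppose that
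$\Psi=M$ for some $s\le\beta-\delta$, and let $x$ attain the maximum in $B$. The
terms of $X_x$ indexed by $A_x$ have a sum bounded by $N$. The other terms have a
sum of $L^2$ norm at most $\sqrt W+N$, which depends only on the spins outside
$A_x$. Therefore
\[
B\le N+\eps(\sqrt W+N)\le2N+\eps\sqrt K\,B\le 2N+B/2 .
\]
So $B\le4N$ and $\Psi\le4KN<M$, a contradiction. Hence $\Psi<M$ at
$s=\beta-\delta$. Now apply (\ref{eq:easy}) and Proposition~\ref{prop:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part 1 follows from Proposition~\ref{prop:gap} and (\ref{eq:BKMP}).
Lemma~\ref{lem:open} shows that $\Lambda(\beta)=\infty$ for $\beta\ge\beta_*$,
and $\tau_2\ge\Lambda_H$ then gives part 2. For part 3, take
$\delta=(\beta-\beta_*)/2$ and $N=\Delta^r$, which bounds the size of
$\{y:d(x,y)<r\}$. If $\eps_\beta(r)^2\le c/\log(2\Delta^r)$, then
Theorem~\ref{thm:criterion} gives $\Lambda(\beta-\delta)<\infty$. This is
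impossible since $\beta-\delta>\beta_*$.
\end{proof}

\noindent{\bf Random-cluster representation.}
Replace each edge by two parallel edges, a {\em blue} one with coupling $s$ and a
{\em red} one with coupling $\beta-s$. This does not change $\mu$. Let $\phi$ be
the associated random-cluster measure \cite{Gr}. A configuration has weight
$2^{\#\text{clusters}}\prod(e^{2J_e}-1)$, where the product is over open edges and
$J_e$ is the coupling. Giving the clusters independent uniform signs produces
$\mu$. Write $T_y$ for the vertex set of the cluster of $y$, and put
\[
h_x(T)=\sum_{u\in T}\hS(x,u).
\]
Then $(\hS S)(x,y)=\phi[h_x(T_y)]$. We need two lemmas.

\begin{Lemma}\label{lem:count}
For all $x,y$, summing over ordered pairs of neighbors $(z',z)$,
\[
\sum_{(z',z)}\phi\big[\one_{z\in T_y}\,\hS^{V\setminus T_y}(x,z')\big]
\le S(x,y)/\delta .
\]
\end{Lemma}
\begin{proof}
Given $T_y$, the configuration on $V\setminus T_y$ has the random-cluster law of
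that subgraph. Conditioning further on all its red edges being closed gives the
random-cluster law at $s$. By FKG, this conditioning can only reduce the
probability of an open blue path from $x$ to $z'$. Hence the term indexed by
$(z',z)$ is at most the probability of the event
\[
\{z\lr y,\quad x\not\lr y,\quad x\text{ is joined to }z'\text{ by an open blue path}\}.
\]
On this event, open the red edge $\{z',z\}$. Two clusters merge, so the weight is
multiplied by $(e^{2(\beta-s)}-1)/2\ge\delta$. In the new configuration
$x\lr y$, and this red edge lies on every open path from $x$ to $y$. It is the
first red edge with that property, because $z'$ can be reached from $x$ through
blue edges. So the new configuration determines $(z',z)$, and with it the old
configuration. The total probability of the new configurations is at most
$\phi[x\lr y]=S(x,y)$.
\end{proof}

\begin{Lemma}\label{lem:tail}
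Let $k\ge1$ be an integer and $L=e\sqrt{2kW}$. For all $z,y$,
\[
\phi\big[h_z(T_z);\ h_z(T_z)>L,\ y\in T_z\big]\le5e^{-k}\,\Psi\,S(z,y).
\]
\end{Lemma}
\begin{proof}
We have $X_z=\sum_Th_z(T)\sigma_T$, where $\sigma_T$ is the sign of the cluster
$T$. Expand $\sigma_z\sigma_yX_z^{2k}$ and average over the signs. Every term has
a nonnegative average, so keeping only the term with $h_z(T_z)^{2k}$ gives
\[
\phi\big[h_z(T_z)^{2k};\ y\in T_z\big]\le\mu[\sigma_z\sigma_yX_z^{2k}].
\]
Apply the Gaussian inequality, distinguishing whether $z$ is paired with $y$.
The right side is at most
\[
(2k-1)!!\,\Big(W^kS(z,y)+2kW^{k-1}\mu[\sigma_zX_z]\,\mu[\sigma_yX_z]\Big).
\]
Here $\mu[\sigma_zX_z]\le\sqrt W\le\Psi$ and $\mu[\sigma_yX_z]\le\Psi S(z,y)$. So
this is at most $3k(2kW)^kW^{-1/2}\Psi S(z,y)$. Multiplying by $L^{1-2k}$ bounds
the expectation in the lemma by $3e\sqrt2\,k^{3/2}e^{-2k}\Psi S(z,y)$. Finally,
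$3e\sqrt2\,k^{3/2}e^{-k}\le5$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\hat\theta=\tanh s$ and $T=T_y$. If $x\notin T$, apply both parts of
Lemma~\ref{lem:SL} at inverse temperature $s$ with $D=T$, and sum over $u\in T$.
Including the case $x\in T$, we obtain
\[
h_x(T)\le\one_{x\in T}\,h_x(T)+
\hat\theta\sum_{(z',z)}\one_{z\in T}\,\hS^{V\setminus T}(x,z')\,h_z(T).
\]
On the right, bound each factor $h$ by $L+h\one_{h>L}$, and take expectations.
By Lemma~\ref{lem:count}, the terms with $L$ contribute at most
$L(1+1/\delta)S(x,y)$.

In the other terms use
$\hat\theta\,\hS^{V\setminus T}(x,z')\le\hat\theta\,\hS(x,z')\le\hS(x,z)$ and
Lemma~\ref{lem:tail}. They contribute at most
\[
5e^{-k}\Psi\Big(S(x,y)+\Delta\sum_z\hS(x,z)S(z,y)\Big)
\le5(\Delta+1)e^{-k}\Psi\,(\hS S)(x,y).
\]
By the choice of $k$, this is at most $\frac12(\hS S)(x,y)$. The left side has
expectation $(\hS S)(x,y)$. Hence $\Psi\le2L(1+1/\delta)$, and $\Psi^2\le KW$
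because $8e^2<60$. The other two bounds follow from $W\le\Psi B$.
\end{proof}

\section{The Threshold Temperature}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
For a suitable $\Delta\ge3$ there are connected $\Delta$-regular graphs with
arbitrarily large girth $\ell$ and diameter $O(\ell)$ \cite{LPS}. Let
$b=\Delta-1$, and fix $\beta$ with $1/b<\theta<1/\sqrt b$. By
\cite[Theorem 1.4]{BKMP} and Proposition~\ref{prop:gap}, $\Lambda_H(\beta)$ is
bounded over $b$-ary trees. It is then bounded over all finite trees with degrees
at most $\Delta$, since these are subgraphs of $b$-ary trees. By
(\ref{eq:BKMP}), point-to-set correlations on such trees decay exponentially,
uniformly in the tree.

\smallskip\noindent{\bf The graphs.}
Take one of the regular graphs above, with $\ell$ large. Start from a
breadth-first spanning tree and add the remaining edges one at a time. At the
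start $\Lambda_H=O(1)$. At the end every row of $S$ has sum at least
$(b\theta)^{\ell/2-2}$, so $\Lambda_H>\ell$.

By the Gaussian inequality, adding an edge $\{u,v\}$ increases $S(x,y)$ by at most
$S(x,u)S(v,y)+S(x,v)S(u,y)$. Since $S$ is positive semidefinite with unit
diagonal,
\begin{equation}\label{eq:row}
\|S(u,\cdot)\|_2^2\le\Lambda_H .
\end{equation}
So each step multiplies $\Lambda_H$ by at most $3$. We can therefore stop at a
graph $H$ with $\ell\le\Lambda_H\le3\ell$. It has girth at least $\ell$, diameter
$O(\ell)$ and relaxation time at least $\ell$. Let $\G$ consist of these graphs.

\smallskip\noindent{\bf Their correlations.}
Let $r\le c_0\ell$, where $c_0<1/4$ is a small constant. The ball of radius $r$
around a vertex $x$ is a tree. Let $\partial$ be the set of vertices at distance
$r$ from $x$. Delete the edges of the ball, and let $\mu'$ and $S'$ refer to the
graph that remains.

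In that graph, distinct $u,v\in\partial$ are more than $\ell/2$ apart. Apply
(\ref{eq:SL}), with $D$ the set of vertices at distance at least
$m=\lfloor\ell/4\rfloor$ from $u$. By Cauchy--Schwarz and (\ref{eq:row}),
\[
S'(u,v)\le\sum_{z:\,d(u,z)=m}\theta^mS'(z,v)
\le\big(3\ell\Delta(b\theta^2)^m\big)^{1/2}.
\]
If $c_0$ is small and $\ell$ is large, the sum of $S'(u,v)$ over all such pairs is
at most $1/4$.

The law of the spins in the ball is the Ising measure of the tree, reweighted by
a factor proportional to
\[
2^{|\partial|}\mu'[\sigma_\partial]
=\sum_{A\subset\partial}\mu'\Big[\prod_{v\in A}\sigma_v\Big]\prod_{v\in A}\sigma_v .
\]
By the Gaussian inequality, this differs from $1$ by at most $e^{1/4}-1<1/2$.
The reweighting does not change the law of $\sigma_x$ given $\sigma_\partial$.
Hence the squared point-to-set correlation at distance $r$ is at most three times
its value on the tree, and so is exponentially small in $r$.

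The point-to-set correlation decreases with $r$, and vanishes once $r$ exceeds
the diameter, which is $O(\ell)$. The exponential bound therefore extends to all
$r$, with a smaller rate that does not depend on $\ell$. Parts 1 and 3 of
Theorem~\ref{thm:main} now force $\beta=\beta_*$.
\end{proof}

\section{Nonamenable Graphs}\label{sec:nonamenable}

In this section $G$ is transitive and $\G=\{G_r\}$. Except in
Lemma~\ref{lem:switch}, $S$ is the correlation matrix of the free Gibbs measure
on $G$. The matrices $S_R$ of the balls $G_R$ increase to $S$. Hence $\Lambda$ is
the norm of $S$ on $\ell^2$, and $\Lambda\le\chi$. By sharpness of the phase
transition \cite{ABF,DT}, $\chi$ is finite for $\beta<\beta_c$ and infinite for
$\beta>\beta_c$.

We will show that on a nonamenable graph $\chi=O(1/(\beta_c-\beta))$ and
$\Lambda=o(1/(\beta_c-\beta))$ as $\beta\uparrow\beta_c$.
Lemma~\ref{lem:open} then finishes the proof. This last step is analogous to
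Hutchcroft's criterion for percolation \cite{H1}.

\subsection{The susceptibility}

\begin{Lemma}\label{lem:switch}
On a finite graph, $S(x,u)S(v,y)-S(x,v)S(u,y)$ is at most each of
\[
\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\qquad\text{and}\qquad
\sum_{\gamma\in\Gamma(x,u)}\rho(\gamma)\,S^{V\setminus\gamma}(v,y).
\]
\end{Lemma}
The first bound is Ginibre's inequality \cite{Gi}. We obtain both from random
currents \cite{Ai}.

\begin{proof}
A current $n:E\to\{0,1,\dots\}$ has weight $\prod_e\beta^{n_e}/n_e!$, and its
sources are the vertices of odd total degree. Let $[\mathcal A]^{A_1,A_2}$ be the
total weight of the pairs $(n_1,n_2)$ in the event $\mathcal A$ with sources
$A_1,A_2$, divided by the total weight of the pairs without sources. Write $uv$
for $\{u\}\triangle\{v\}$. Connections refer to the support of $n_1+n_2$. The
switching lemma says that if $\mathcal A$ depends only on $n_1+n_2$ and implies
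$u\lr v$, then
$[\mathcal A]^{A_1,A_2}=[\mathcal A]^{A_1\triangle uv,\,A_2\triangle uv}$.

Let $Q=[u\not\lr v]^{xu,vy}$. Switching $uv$ gives
\[
S(x,u)S(v,y)-Q=[u\lr v]^{xv,uy}\le S(x,v)S(u,y).
\]
So it suffices to bound $Q$. Switching $uv$ and then $vy$ gives
\[
\Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)=[u\not\lr v]^{xy\triangle uv,\,\emptyset}
\ge[u\not\lr v,\ v\lr y]^{xy\triangle uv,\,\emptyset}=Q .
\]

For the second bound, condition on the vertex set $T$ of the cluster of $u$.
Outside $T$ the two currents are unconstrained, so the sources $vy$ of $n_2$ can
be replaced by the factor $S^{V\setminus T}(v,y)$. The edges where $n_1$ is odd
form a term of the high temperature expansion of $S(x,u)$, with the same weight.
Its backbone $\gamma$ lies in $T$, so
$S^{V\setminus T}(v,y)\le S^{V\setminus\gamma}(v,y)$. Summing over $n_1$ and the
sourceless $n_2$ proves the claim.
\end{proof}

For the rest of this subsection and the next, $G$ is nonamenable. Ginibre's
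inequality was used by Lebowitz and Pfister \cite{LP} to bound surface tension.
Here it converts isoperimetry into a bound on $\chi$.

\begin{Lemma}\label{lem:chi}
We have $\beta_c<\infty$, and $\chi(\beta)\le1/(\iota(\beta_c-\beta))$ for
$\beta<\beta_c$.
\end{Lemma}
\begin{proof}
Let $\chi_R(v)=\sum_yS_R(v,y)$, which increases to $\chi$. The covariance in
Lemma~\ref{lem:switch} is symmetric in $u$ and $v$. Summing over $y$ and over the
edges of $G_R$ therefore gives
\[
\frac{d}{d\beta}\chi_R(o)\ge
\sum_{\{u,v\}}\big|S_R(o,u)\chi_R(v)-S_R(o,v)\chi_R(u)\big| .
\]
Integrate and let $R\to\infty$. For $\beta<t<\beta_c$, Fatou's lemma yields
\[
\chi(t)-\chi(\beta)\ge\int_\beta^t\chi\sum_{\{u,v\}}|S(o,u)-S(o,v)|
\ge\iota\int_\beta^t\chi^2 .
\]
The last step applies the definition of $\iota$ to the level sets of
$S(o,\cdot)$. Thus $\xi(t)=\chi(\beta)+\iota\int_\beta^t\chi^2$ satisfies
$\xi'\ge\iota\xi^2$ almost everywhere. So $1/\chi(\beta)\ge\iota(t-\beta)$ for
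every $t\in(\beta,\beta_c)$.
\end{proof}

\subsection{The operator norm}

Let $P$ be the transition matrix of simple random walk $(X_i)$ on $G$. Its norm
$\lambda$ on $\ell^2$ is less than $1$ by nonamenability. For $\beta<\beta_c$ we
have
\begin{equation}\label{eq:schramm}
\E\,S(X_0,X_m)\le\lambda^m .
\end{equation}
This is the analogue of a lemma of Schramm for percolation; see \cite{Ko,H1}.
Indeed, the left side is at most $\Lambda\lambda^m$ by Cauchy--Schwarz. It is
supermultiplicative in $m$ by Griffiths' inequalities and transitivity, so the
factor $\Lambda$ can be dropped.

\begin{Proposition}\label{prop:norm}
For every $k$ with $6k\lambda^k\le1/2$ there is $C_k$ such that, for all
$\beta\in[\beta_c/2,\beta_c)$,
\[
\Lambda\le8(k+1)^4\lambda^{2k}\chi+C_k\sqrt\chi .
\]
\end{Proposition}

\begin{proof}
Fix a finitely supported function $a\ge0$ on the vertices. Give a walk
$X=(X_0,\dots,X_{3k})$ the weight $\pi(X)=a(X_0)\Delta^{-3k}$, and let $D(X)$ be
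its set of vertices. Then
\[
\sum_X\pi(X)\one_{X_i=w}=(P^ia)(w).
\]
Let $I=\{0,\dots,k\}$, $J=\{2k,\dots,3k\}$ and $\tilde a=\sum_{i\in I}P^ia$. For
$i\in I$ and $j\in J$, fix a self-avoiding path $\eta=\eta(X,i,j)$ from $X_i$ to
$X_j$ within $D(X)$. Its length is at most $3k$.

Fix a vertex $x$. We work in a ball $G_R=(V,E)$ that contains $x$ and all walks
of positive weight. Let $\Gamma_x=\bigcup_y\Gamma(x,y)$. Its total $\rho$-weight
is at most $\chi$.

Say that an admissible $\gamma\in\Gamma_x$ {\em follows $(X,i,j)$ at time $t$} if
$\gamma=\gamma_1\eta\gamma_2$, where $\gamma_1$ has length $t$ and meets $D(X)$
only at its last vertex $X_i$. Such a $\gamma_1$ cancels no edge inside $D(X)$,
so $\eta$ is always admissible after it. Define
\[
N_t(\gamma)=\sum\frac{\pi(X)}{\rho_{E\setminus\bar\gamma_1}(\eta)},\qquad
N(\gamma)=\sum_tN_t(\gamma),
\]
where the first sum is over the triples followed at time $t$. By
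(\ref{eq:backbone}), the denominator cancels the cost of following $\eta$.

\smallskip\noindent{\bf First moment.}
Fix $X$ and write $D=D(X)$. For a path $\gamma_1$ from $x$ that meets $D$ only at
its last vertex, put
\[
\Phi(\gamma_1)=\sum_{j\in J}\sum_y
S^{(V\setminus(\gamma_1\cup D))\cup\{X_j\}}(X_j,y).
\]
Every edge cancelled by $\gamma_1\eta$ touches $(\gamma_1\cup D)\setminus\{X_j\}$.
Summing over $\gamma_2$ therefore gives
\begin{equation}\label{eq:first1}
\sum_{\gamma\in\Gamma_x}\rho(\gamma)N(\gamma)\ge\sum_X\pi(X)\,m(X),\qquad
m(X)=\sum_{i\in I}\ \sum_{\gamma_1:\,x\to X_i}\rho(\gamma_1)\Phi(\gamma_1).
\end{equation}

To bound $m(X)$, let $u=X_0$ and $v=X_{3k}$. Lemma~\ref{lem:switch}, summed over
$y$, gives
\begin{equation}\label{eq:first2}
S_R(x,u)\chi_R(v)-\chi S(x,v)\le
\sum_{\gamma\in\Gamma(x,u)}\rho(\gamma)\sum_yS^{V\setminus\gamma}(v,y).
\end{equation}
On the right, let $\gamma_1$ be the part of $\gamma$ up to its first visit to $D$.
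The paths for which $\gamma_1$ ends outside $\{X_i:i\in I\}$ contribute at most
$\chi\sum_{i>k}S(x,X_i)$. For the other paths, apply (\ref{eq:SL}) to
$S^U(y,v)$ with $U=(V\setminus\gamma_1)\cup D$. This set contains
$V\setminus\gamma$, so
\[
\sum_yS^{V\setminus\gamma}(v,y)\le\chi\sum_{j<2k}S(X_j,v)+\Phi(\gamma_1).
\]
The paths $\gamma$ have total weight at most $S(x,u)$. Those that extend a given
$\gamma_1$ have total weight at most $\rho(\gamma_1)$. Hence (\ref{eq:first2})
implies
\[
m(X)\ge S_R(x,X_0)\chi_R(X_{3k})-\chi S(x,X_0)\sum_{j<2k}S(X_j,X_{3k})
-2\chi\sum_{i>k}S(x,X_i).
\]
Insert this in (\ref{eq:first1}) and use (\ref{eq:schramm}). The sum over $X$ is
finite, so
\begin{equation}\label{eq:first}
\liminf_{R\to\infty}\sum_\gamma\rho(\gamma)N(\gamma)\ge\chi f(x),\qquad
f=(1-2k\lambda^k)Sa-2\sum_{i=k+1}^{3k}SP^ia .
\end{equation}

\noindent{\bf Second moment.}
We have
\[
N^2\le(6k+1)\sum_tN_t^2+2\sum_{t'>t+3k}N_tN_{t'} .
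\]
If $N_t(\gamma)>0$, then $\gamma$ visits some vertex $w$ for the first time at
time $t$. By (\ref{eq:weights}), $N_t\le(k+1)\kappa^{-3k}\tilde a(w)$, where
$\kappa=2^{-\Delta}\tanh(\beta_c/2)$. The paths in $\Gamma_x$ that visit $w$ have
total weight at most $S(x,w)\chi$. So the first sum contributes at most
$C_k'\,\chi\,(S\tilde a^2)(x)$, with $C_k'$ independent of $\beta$.

In the second sum, a path that follows $(X,i,j)$ and later $(X',i',j')$ has the
form $\gamma_1\eta\gamma_2\eta'\gamma_3$, where
\[
\gamma_1\in\Gamma(x,X_i),\qquad\gamma_2\in\Gamma(X_j,X'_{i'}),\qquad
\gamma_3\in\Gamma_{X'_{j'}} .
\]
The weights of $\eta$ and $\eta'$ cancel against the denominators in $N_t$ and
$N_{t'}$. Summing over $\gamma_3$, then $\gamma_2$, then $\gamma_1$ leaves at most
$\pi(X)\pi(X')S(x,X_i)S(X_j,X'_{i'})\chi$. Summing over both triples, we conclude
that
\begin{equation}\label{eq:second}
\sum_\gamma\rho(\gamma)N(\gamma)^2\le\chi\,(Sq)(x),
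\end{equation}
where
\[
q=C_k'\,\tilde a^2+2(k+1)\sum_{i\in I,\,j\in J}(P^ia)\cdot(P^{j-i}S\tilde a)
\]
and products of functions are pointwise. Since $j\ge2k$ and
$\|\tilde a\|_2\le(k+1)\|a\|_2$, Cauchy--Schwarz gives
\[
\|q\|_1\le\big(C_k''+2(k+1)^4\lambda^{2k}\Lambda\big)\|a\|_2^2,
\qquad C_k''=(k+1)^2C_k' .
\]

\noindent{\bf Conclusion.}
The total weight of $\Gamma_x$ is at most $\chi$. So (\ref{eq:first}),
(\ref{eq:second}) and Cauchy--Schwarz give $f_+(x)^2\le(Sq)(x)$, where $f_+$ is
the positive part of $f$. Summing over $x$ gives
$\|f_+\|_2^2\le\chi\|q\|_1$. On the other hand,
\[
\|f_+\|_2\ge(1-2k\lambda^k)\|Sa\|_2-4k\lambda^k\Lambda\|a\|_2 .
\]
Because $S$ has nonnegative entries, we can choose $a$ with $\|a\|_2=1$ and
$\|Sa\|_2$ arbitrarily close to $\Lambda$. As $6k\lambda^k\le1/2$, we obtain
\[
\Lambda^2\le4\chi\big(C_k''+2(k+1)^4\lambda^{2k}\Lambda\big),
\]
and the proposition follows.
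\end{proof}

\subsection{Proof of Theorem \ref{thm:transitive}}
If $G$ is amenable, testing $S$ against the indicators of F{\o}lner sets gives
$\Lambda\ge\chi$. So $\Lambda=\chi$ and $\beta_*=\beta_c$.

Let $G$ be nonamenable. The bound on $\chi$ is Lemma~\ref{lem:chi}. Together with
Proposition~\ref{prop:norm}, it gives
\[
\limsup_{\beta\uparrow\beta_c}\,(\beta_c-\beta)\Lambda(\beta)
\le8(k+1)^4\lambda^{2k}/\iota
\]
for all large $k$. The limit is therefore zero, and
$1/(\Delta\Lambda(\beta))>\beta_c-\beta$ for some $\beta<\beta_c$. By
Lemma~\ref{lem:open}, $\beta_*>\beta_c$. Also
$\Lambda^2\ge\sum_y\theta^{2d(o,y)}$, which is infinite for large $\beta$ because
$G$ has exponential growth. Hence $\beta_*<\infty$.

Now let $\beta_c<\beta<\beta_*$. Theorem~\ref{thm:main} gives $\tau_2(G_r)=O(1)$.
So (\ref{eq:BKMP}) holds uniformly in the balls and passes to the free Gibbs
measure. For a local function, the conditional expectation given the spins at
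distance $r$ from $o$ therefore converges in $L^2$ to a constant. By the Markov
property, the same holds given all spins at distance at least $r$. The free
measure thus has a trivial tail, so it is extremal. It is invariant under a
global spin flip, so it equals neither the plus nor the minus measure. Being
extremal, it is not a mixture of them. \qed

\section{Open Problems}

\begin{Problem}
Can $c/\sqrt r$ in part 3 of Theorem~\ref{thm:main} be replaced by a positive
constant, as it can on regular trees?
\end{Problem}
\noindent
We have not proved this for general families. It would follow if the factor $k$
could be removed from Proposition~\ref{prop:key}.

\begin{Problem}
Let $G$ be transitive and $\beta>\beta_*$. Is $\tau_2(G_r)$ at least a positive
power of the volume of $G_r$?
\end{Problem}
\noindent
For regular trees this is part of \cite[Theorem 1.4]{BKMP}.

\begin{Problem}
With plus boundary conditions, is the relaxation time on the balls of a
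hyperbolic tiling bounded at every temperature?
\end{Problem}
\noindent
Our results give this for $\beta<\beta_*$, a range that includes $\beta_c$.
It holds at all temperatures on regular trees \cite{MSW}, and at low temperature
on the graphs of \cite{Bi}.

\end{document}
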